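# The favorite region conjecture for directed polymers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vargas proved that the endpoint law of a directed polymer with infinite annealed free energy is asymptotically purely atomic. Bates and Chatterjee proved pure atomicity throughout the low-temperature phase under exponential moment assumptions. They also showed that, for a positive density of lengths, nearly all the mass lies in one bounded region. We prove that this holds with full density, which is their form of the favorite region conjecture. The result holds almost surely, in every dimension, throughout the low-temperature phase, and under Vargas's original moment assumptions. We also prove localization along the whole path, superpolynomial decay of the ordered atoms, and divergence of free energy fluctuations along a set of lengths of density one.

## 1. Introduction

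### 1.1 The model

Fix $d\ge1$ and $\beta>0$. Let $\omega$ be simple random walk on $\mathbb Z^d$ started at $0$, with law $P$. Let $(\eta(t,x))_{t\ge1,\,x\in\mathbb Z^d}$ be i.i.d., with law $\mathbb P$. As in Vargas [V], we assume only that
$$\mathbb E|\eta|<\infty,\qquad \int_0^\infty \mathbb P(\eta>u)^{1/(d+1)}\,du<\infty. \tag{H}$$
The polymer measure of length $N$ is
$$\mu_N(d\omega)=Z_N^{-1}\exp\Big(\beta\sum_{t=1}^N\eta(t,\omega_t)\Big)P(d\omega),$$
where $Z_N$ is the normalizing constant. The quenched and annealed free energies are
$$p=\lim_N \tfrac1N\mathbb E\log Z_N=\sup_N\tfrac1N\mathbb E\log Z_N,\qquad \lambda=\log\mathbb Ee^{\beta\eta}.$$
Under (H), $p$ is finite [V, Section 3.1], while $\lambda$ may be infinite. The *low-temperature phase* is defined by
$$p<\lambda. \tag{LT}$$
This includes the case $\lambda=\infty$. For nonconstant environments with all exponential moments, it includes every $\beta>0$ when $d=1,2$ [CV, L].

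Let $\nu_{N,t}$ be the law of $\omega_t$ under $\mu_N$, and let $f_N=\nu_{N,N}$ be the endpoint law. We write $|\cdot|$ for the $\ell^1$ norm on $\mathbb Z^d$ and $\|\cdot\|$ for the $\ell^1$ norm of a signed measure. For a finitely supported probability $\nu$ on $\mathbb Z^d$, let $x(\nu)$ be its mode, with ties broken lexicographically. Set
$$\psi_K(\nu)=\nu\{y:|y-x(\nu)|>K\},\qquad \tau_M(\nu)=\min_{\#B\le M}\nu(B^c).$$
Thus $\psi_K$ is the mass far from the mode, and $\tau_M$ is the mass outside the $M$ largest atoms.

### 1.2 Previous results

Carmona–Hu [CH] and Comets–Shiga–Yoshida [CSY] showed that, at low temperature, the endpoint law has a macroscopic atom for a positive density of lengths. Vargas [V, Theorem 3.2 and Corollary 3.3] proved that, under (H) and $\lambda=\infty$, macroscopic atoms carry all the mass, in Cesàro mean and in probability.

The strongest general results are due to Bates–Chatterjee [BC1] and Bates [B1]. Assume that $\mathbb Ee^{\beta'|\eta|}<\infty$ for some $\beta'>\beta$. Then (LT) implies almost sure asymptotic pure atomicity. It also implies *geometric localization with positive density*: for each $\delta>0$ there are $K$ and $\theta>0$ such that, almost surely,
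$$\liminf_{n\to\infty}\frac1n\#\{N\le n:\ f_N\text{ gives mass}>1-\delta\text{ to a set of diameter}\le K\}\ge\theta. \tag{1}$$
If $p=\lambda$, this density is zero for all $\delta\in(0,1)$ and all $K$ [B1, Theorem 1.2].

The assertion that $\theta$ in (1) can be taken arbitrarily close to $1$ is called *geometric localization with full density*, or the *favorite region conjecture*. It was derived in [BC1] from an unverified "single copy condition". Bates [B1] points out that it fails on trees, and raises the possibility that it holds only in low dimensions. A favorite region has been established for exactly solvable models with $d=1$: the stationary log-gamma polymer [CN] and the continuum polymer [DZ].

Localization along the path, in the sense of overlap with one or finitely many paths, is known for Gaussian environments [BC2, B2] and for a class of bounded environments at large $\beta$ [C]. Divergence of the fluctuations of $\log Z_N$ is known for broad classes of environments when $d=1$ [P, BC3].

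### 1.3 New results

All four theorems assume (H) and (LT), and hold for every $d\ge1$.

**Theorem 1 (favorite region).**

(a) There are deterministic numbers $\varepsilon_K\to0$ such that, almost surely,
$$\limsup_{n\to\infty}\frac1n\sum_{N=1}^n\mu_N\big(|\omega_N-x(f_N)|>K\big)\le\varepsilon_K .$$
In particular, for every $\delta>0$ there is a deterministic $K$ for which (1) holds with $\theta=1-\delta$.

(b) For every $b>0$, almost surely,
$$\lim_{M\to\infty}\limsup_{n\to\infty}\frac1n\#\{N\le n:\tau_M(f_N)>M^{-b}\}=0.$$

Part (a) strengthens Vargas's theorem directly. The sites of mass at most $\epsilon$ under $\mu_{j-1}(\omega_j\in\cdot)$ have total mass at most $\psi_K(f_{j-1})+(2K+3)^d\epsilon$. So his pure atomicity holds almost surely, and the atoms lie in one bounded region. By the converse in [B1] quoted above, (LT) cannot be dropped.

For $0\le u\le v\le N$, define
$$D_N(u,v)=\sum_{x,y}\big|\mu_N(\omega_u=x,\omega_v=y)-\nu_{N,u}(x)\nu_{N,v}(y)\big|.$$

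**Theorem 2 (one corridor, and decay of correlations).**
$$\lim_{K\to\infty}\limsup_{m\to\infty}\frac1m\sum_{N=1}^m\ \max_{0\le t\le N}\mathbb E\,\psi_K(\nu_{N,t})=0,$$
$$\lim_{n\to\infty}\limsup_{m\to\infty}\frac1m\sum_{N=n}^m\ \max_{0\le t\le N-n}\mathbb E\,D_N(t,t+n)=0.$$

**Theorem 3 (fractional moments).** For every $\theta\in(0,1]$,
$$\lim_{n\to\infty}\frac1n\log\mathbb EZ_n^\theta>\theta p,$$
where the limit may be $+\infty$.

**Theorem 4 (fluctuations).** There is a set $\mathcal N\subset\mathbb N$ of density one such that, for every $h>0$,
$$\lim_{N\to\infty,\ N\in\mathcal N}\ \sup_{z\in\mathbb R}\mathbb P(z\le\log Z_N\le z+h)=0.$$
In particular, $\operatorname{Var}(\log Z_N)\to\infty$ along $\mathcal N$.

Like the results of [V, BC1, B1], our localization statements are averaged over the length $N$. We do not prove tightness along every sequence of lengths, and we give no rate for $\varepsilon_K$.

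### 1.4 Method

The main operation is to insert a slab of fresh environment into the polymer. Section 3 uses insertion and polynomial volume growth to prove Theorem 3, a statement that fails on trees. Section 4 deduces that a polymer with many competitive positions would gain too much free energy from an insertion. Section 5 uses this to show that, when $k$ time layers are resampled, only $e^{o(k)}$ positions compete. Most layers then have little influence on the competition, which forces decay of correlations. Since the walk has bounded steps, decay of correlations gives a single favorite region.

Several ingredients have antecedents. The use of very favorable stretches of logarithmic length is inspired by Junk–Lacoin [JL]. The lower bound in (7) is the argument of Comets–Vargas [CV]. Slab insertion appears, for a different purpose, in Fukushima–Junk [FJ]. Step 1 of Proposition 10 is a Markov chain variant of the pinning lemma [Mo]. Step 3 is a resampling analogue of Gaussian integration by parts.

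## 2. Preliminaries

Subtracting $p/\beta$ from $\eta$, **we assume from now on that $p=0$**. Put $W(t,x)=e^{\beta\eta(t,x)}$. Then $\mathbb E\log Z_n\le0$, and (LT) says that $\mathbb EW\in(1,\infty]$. In particular, $W$ is not constant.

For $a\le b$, let
$$Z_{a,b}(x,y)=\sum_{\omega_a=x,\ \omega_b=y}\ \prod_{t=a+1}^b\frac{W(t,\omega_t)}{2d},$$
where the sum is over nearest-neighbor paths. For even $s$, put
$$V_s(x)=Z_{0,s}(x,x),\qquad V_s=V_s(0),\qquad \ell_s=\mathbb E(\log V_s)_-.$$

We also allow the walk to start from a finitely supported probability $f$. The corresponding objects are $Z_N^f$, $\mu_N^f$ and $\nu^f_{N,t}$. Under $\mu_N^f$, the path is a time-inhomogeneous Markov chain. The variable $\log Z_N^f$ is integrable by (H).

**Elementary bounds.** Let $U(x)>0$ be random variables, each distributed as $U$, and let $\nu$ be a deterministic probability. Then
$$\mathbb E\Big(\log\sum_x\nu(x)U(x)\Big)_-\le\mathbb E(\log U)_-,\qquad \mathbb P\Big(\sum_x\nu(x)U(x)<\frac u2\Big)\le2\,\mathbb P(U<u). \tag{2}$$
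The first bound is Jensen's inequality. The second is Markov's inequality applied to $\nu\{x:U(x)<u\}$.

The variables $V_s(x)$ and $V_s(y)$ are independent when $|x-y|>s$. Hence, for measurable $g$ with values in $[0,1]$ and finitely supported $c\ge0$,
$$\operatorname{Var}\Big(\sum_xc(x)g(V_s(x))\Big)\le(2s+1)^d\,\mathbb Eg(V_s)\sum_xc(x)^2. \tag{3}$$

**Insertion.** Let $0\le t\le N$ and let $s$ be even. Obtain $W^-$ from $W$ by deleting the layers $t+1,\dots,t+s$ and shifting all later layers back by $s$. Then $W^-$ has the law of $W$ and is independent of the deleted layers. Keeping only the paths with $\omega_{t+s}=\omega_t$ gives
$$Z^f_{N+s}(W)\ \ge\ Z_N^f(W^-)\sum_x\nu^-_t(x)\,Z_{t,t+s}(x,x), \tag{4}$$
where $\nu_t^-$ is $\nu^f_{N,t}$ computed in $W^-$. The field $(Z_{t,t+s}(x,x))_x$ is a copy of $(V_s(x))_x$ and is independent of $W^-$.

**Lemma 5.**

(a) $\ell_s=o(s)$ along even $s$, and $\mathbb E|\log Z_n|=o(n)$.

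(b) $\limsup_n n^{-1}\log Z_n\le0$ almost surely.

*Proof.* (a) Fix $\varepsilon\in(0,1)$. Since $\max_yZ_{0,n}(0,y)\ge(2n+1)^{-d}Z_n$, we can fix $n$ with
$$\mathbb E\log\max_yZ_{0,n}(0,y)\ge-\varepsilon n.$$
Let $x_0=0$, and let $x_i$ maximize $Z_{(i-1)n,in}(x_{i-1},\cdot)$, with ties broken uniformly at random. The increments $x_i-x_{i-1}$ are i.i.d., bounded and symmetric. The logarithms of the maxima are i.i.d. and integrable.

Let $j=\lfloor(1-\varepsilon)s/n\rfloor$. With probability tending to one as $s\to\infty$, the first $j$ logarithms sum to at least $-2\varepsilon s$, and $|x_j|\le s-jn$. On this event, since $s$ is even, there is a path from $(jn,x_j)$ to $(s,0)$. Choose it as a function of $x_j$. Its log-weight is a sum of at most $\varepsilon s+n$ fresh copies of $\log(W/2d)$. Thus $\mathbb P(\log V_s\ge-C\varepsilon s)\to1$, with $C$ independent of $\varepsilon$.

So $(\log V_s)_-/s\to0$ in probability. These variables are uniformly integrable, because each is bounded by the average of $|\log(W/2d)|$ along one fixed path. Hence $\ell_s=o(s)$.

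We have $Z_s\ge V_s$ and $Z_{s+1}\ge V_sW(s+1,e_1)/2d$, so $\mathbb E(\log Z_n)_-=o(n)$. Together with $\mathbb E\log Z_n\le0$, this proves (a).

(b) Fix $K>0$, and let $\bar Z_n$ be the partition function for $\eta\wedge K$. For a finitely supported probability $\nu$, put
$$U_\nu=\log\sum_y\nu(y)e^{\beta(\eta(1,y)\wedge K)}.$$
Then $-\beta\sum_y\nu(y)|\eta(1,y)|\le U_\nu\le\beta K$. So the variables $U_\nu-\mathbb EU_\nu$ are uniformly integrable and bounded above by a constant $C$. For $u\le C$ and $0<\theta\le1$, we have $e^{\theta u}-1-\theta u\le C'\theta\min(\theta u^2,|u|)$. Therefore
$$\sup_\nu\mathbb Ee^{\theta(U_\nu-\mathbb EU_\nu)}=1+o(\theta)\qquad(\theta\downarrow0).$$

Given all layers other than $j$, the variable $\log\bar Z_n$ is a constant plus a copy of some $U_\nu$. Consider the Doob martingale of $\log\bar Z_n$ obtained by revealing one layer at a time. By Jensen's inequality, each increment has conditional exponential moment of order $\theta$ at most $1+o(\theta)$. Since $\mathbb E\log\bar Z_n\le0$,
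$$\mathbb P(\log\bar Z_n>\varepsilon n)\le\big(e^{-\theta\varepsilon}(1+o(\theta))\big)^n.$$
Taking $\theta$ small and using Borel–Cantelli gives $\limsup n^{-1}\log\bar Z_n\le0$ almost surely.

We now use Martin's theorem [Ma]. For i.i.d. nonnegative weights $X$ on $\mathbb Z^{d+1}$ with $I=\int_0^\infty\mathbb P(X>u)^{1/(d+1)}du<\infty$, it states that the maximal weight of a connected set of $n$ sites containing the origin, divided by $n$, converges almost surely to a constant at most $c_dI$. A polymer path of length $n$ lies in such a set with $2n+1$ sites. Taking $X=(\eta-K)_+$ gives
$$\limsup_n\frac1n(\log Z_n-\log\bar Z_n)\le2c_d\beta\int_K^\infty\mathbb P(\eta>u)^{1/(d+1)}du.$$
Let $K\to\infty$. ∎

## 3. Fractional moments

For $\theta\in(0,1]$, concavity gives $\mathbb EZ_{n+m}^\theta\ge\mathbb EZ_n^\theta\,\mathbb EZ_m^\theta$. Hence the limit in Theorem 3 exists, and the theorem is equivalent to the following statement for every $\theta\in(0,1]$:
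$$\mathbb EZ_n^\theta>1\quad\text{for some }n. \tag{5}$$

**Lemma 6.** If (5) holds for a given $\theta\in(0,1]$, then there are an even integer $\sigma$ and $c>0$ such that
$$\mathbb P(V_{r\sigma}\ge e^{cr})\ge e^{-\theta cr}\quad\text{for all large integers }r. \tag{6}$$

*Proof.* By supermultiplicativity, $\mathbb EZ_n^\theta>(2n+1)^d$ for some $n$. Since $Z_n^\theta\le\sum_yZ_{0,n}(0,y)^\theta$, there is $y$ with $\mathbb EZ_{0,n}(0,y)^\theta>1$. Put $\sigma=2n$. Then $V_\sigma\ge Z_{0,n}(0,y)Z_{n,2n}(y,0)$, and the two factors are i.i.d. by reflection symmetry. So we can choose $H<\infty$ such that $U=V_\sigma\wedge H$ satisfies $\phi:=\mathbb EU^\theta>1$.

Let $a$ be the mean of $\log U$ under the tilted law $\phi^{-1}U^\theta d\mathbb P$. It is finite, and $\theta a\ge\log\phi$ because relative entropy is nonnegative. Set $\varepsilon=(\log\phi)/(4\theta)$ and $c=a-\varepsilon>0$.

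The variable $V_{r\sigma}$ dominates a product $\Pi$ of $r$ independent copies of $U$. By the law of large numbers under the tilted law, for large $r$,
$$\mathbb P\big(e^{(a-\varepsilon)r}\le\Pi\le e^{(a+\varepsilon)r}\big)\ge\tfrac12\phi^re^{-\theta(a+\varepsilon)r}=\tfrac12\phi^{r/2}e^{-\theta cr}.$$
This implies (6). ∎

**Proof of Theorem 3.** Suppose that (5) fails for some $\theta\in(0,1]$, and let $\alpha$ be the supremum of such $\theta$. By Fatou's lemma,
$$\mathbb EZ_n^\alpha\le1\quad\text{for all }n.$$
Since $\mathbb EZ_1>1$, we have $\alpha<1$. By the definition of $\alpha$, (5) holds for every $\theta\in(\alpha,1]$.

Put $b_n=\mathbb EZ_n^{\alpha/2}$. We claim that
$$(2n+1)^{-d}\le b_n\le1. \tag{7}$$
The upper bound is Cauchy–Schwarz. For the lower bound, decompose paths at the times $n,2n,\dots,jn$ to get
$$e^{\frac\alpha2\mathbb E\log Z_{jn}}\le b_{jn}\le\Big(\sum_y\mathbb EZ_{0,n}(0,y)^{\alpha/2}\Big)^j\le\big((2n+1)^db_n\big)^j.$$
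Take $j$-th roots and let $j\to\infty$.

*Step 1: atoms under a tilted law.* For even $s$, we have $\mathbb EV_s=(\mathbb EW)^sP(\omega_s=0)\ge(\mathbb EW)^s(s+1)^{-d}$. So we can fix an even $s_0$ and $H<\infty$ with $\mathbb E(V_{s_0}\wedge H)\ge2\cdot8^{2/\alpha}$. By (3) and Chebyshev's inequality, there is $\delta>0$ such that
$$\max_x\nu(x)\le\delta\quad\Longrightarrow\quad\mathbb P\Big(\sum_x\nu(x)V_{s_0}(x)\ge8^{2/\alpha}\Big)\ge\frac12.$$
Then (4) gives, for all $0\le t\le N$,
$$b_{N+s_0}\ge4\,\mathbb E\big[Z_N^{\alpha/2};\ \max_x\nu_{N,t}(x)\le\delta\big].$$

The sequence $(b_n)$ is positive and bounded, so $b_{N+s_0}\le2b_N$ for infinitely many $N$. From now on, $N$ is a large integer with this property. Under $d\widetilde{\mathbb P}=b_N^{-1}Z_N^{\alpha/2}d\mathbb P$, the event $\{\max_x\nu_{N,t}(x)\le\delta\}$ has probability at most $1/2$. Hence
$$\widetilde{\mathbb E}\max_x\nu_{N,t}(x)\ge\delta/2\qquad(0\le t\le N). \tag{8}$$

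*Step 2: exceptional slabs.* Fix $\theta\in(\alpha,1]$ with $(3d+2)(\theta-\alpha)/\alpha<1/2$, and take $\sigma,c$ from Lemma 6. Let $r$ be the least integer for which $A=e^{cr}$ satisfies $A^\alpha\ge N^{3d+2}$. Put $s=r\sigma=O(\log N)$ and $q=\mathbb P(V_s\ge A)$. Markov's inequality and (6) give, for large $N$,
$$q\le N^{-3d-2},\qquad qA^\alpha\ge A^{\alpha-\theta}\ge N^{-1/2}. \tag{9}$$

Slab $i$ consists of the layers $(i-1)s+1,\dots,is$. Call it *exceptional* if $Z_{(i-1)s,is}(x,x)\ge A$ for some $|x|\le N$. Let $m=\lfloor N/s\rfloor$, and let $B$ be the event that one of the first $m$ slabs is exceptional. Then $\mathbb P(B)\le N(2N+1)^dq=O(N^{-2d-1})$. By Cauchy–Schwarz and (7),
$$\widetilde{\mathbb P}(B)\le b_N^{-1}\mathbb P(B)^{1/2}\longrightarrow0.$$

Define
$$x_i=x(\nu_{N,is}),\qquad R=\frac1{m+1}\sum_{i=0}^m\nu_{N,is}(x_i)\in[0,1].$$
By (8), $\widetilde{\mathbb E}[R\mathbf 1_{B^c}]\ge\delta/4$ for large $N$. Fix $k=4d+1$. Two applications of Jensen's inequality give
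$$\mathbb E[Z_N^\alpha R^k\mathbf 1_{B^c}]\ge\big(b_N\widetilde{\mathbb E}[R^{k/2}\mathbf 1_{B^c}]\big)^2\ge(2N+1)^{-2d}(\delta/4)^k. \tag{10}$$

*Step 3: inserting $k$ exceptional slabs.* For $J=\{j_1<\dots<j_k\}\subset\{1,\dots,m+k\}$, let $E_J$ be the event that the exceptional slabs among the first $m+k$ are exactly those in $J$. These events are disjoint.

Let $W^J$ be the environment with the slabs in $J$ deleted, and put $i_l=j_l-l$. The map $J\mapsto(i_1,\dots,i_k)$ is a bijection onto the sequences $0\le i_1\le\dots\le i_k\le m$. The environment $W$ is recovered by inserting slab $j_l$ at time $i_ls$ of $W^J$, for each $l$.

Compute $Z_N$, $\mu_N$, the $x_i$ and $B$ in the environment $W^J$. Let
$$U_l=Z_{(j_l-1)s,\,j_ls}(x_{i_l},x_{i_l}),$$
computed in the deleted slab $j_l$ of $W$. Given $W^J$, the $U_l$ are independent copies of $V_s$. Keeping only the paths that enter and leave each slab $j_l$ at $x_{i_l}$ gives
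$$Z_{N+ks}(W)\ge Z_N\,\mu_N(\omega_{i_ls}=x_{i_l}\text{ for all }l)\prod_{l=1}^kU_l.$$
If $W^J\notin B$ and every $U_l\ge A$, then $E_J$ occurs, because $|x_i|\le N$. Each $W^J$ has the law of $W$, and $u^\alpha\ge u$ on $[0,1]$. Summing over $J$ therefore yields
$$\mathbb EZ_{N+ks}^\alpha\ge(qA^\alpha)^k\,\mathbb E\Big[Z_N^\alpha\mathbf 1_{B^c}\sum_{i_1\le\dots\le i_k}\mu_N(\omega_{i_ls}=x_{i_l}\text{ for all }l)\Big].$$
The inner sum is at least
$$\frac1{k!}\,\mu_N\Big[\Big(\sum_{i=0}^m\mathbf 1_{\{\omega_{is}=x_i\}}\Big)^k\Big]\ge\frac{(m+1)^kR^k}{k!}.$$
With (9) and (10), we obtain a constant $c'>0$, independent of $N$, such that
$$1\ge\mathbb EZ_{N+ks}^\alpha\ge c'\,\frac{N^{k/2-2d}}{(\log N)^k}=c'\,\frac{N^{1/2}}{(\log N)^k}.$$
This is false for large $N$. ∎

Consequently, **the conclusion of Lemma 6 holds for every $\theta\in(0,1]$.**

## 4. Few competitive positions

### 4.1 Averaging over lengths and initial laws

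To obtain almost sure results, we will restart the polymer from its own endpoint law. We therefore need estimates that are uniform over a class of initial laws.

Call a finitely supported probability $f$ *$(m,\delta)$-tame* if
$$\frac1m\sum_{N=1}^m\mathbb P(\log Z_N^f>\delta m)\le\delta.$$
By Lemma 5(a), for each $\delta>0$ the point mass at $0$ is $(m,\delta)$-tame for all large $m$. For a bounded, nonnegative, deterministic function $G(f,N)$, define
$$\langle G\rangle=\lim_{\delta\downarrow0}\ \limsup_{m\to\infty}\ \sup_{f\ (m,\delta)\text{-tame}}\ \frac1m\sum_{N=1}^mG(f,N).$$
The outer limit exists by monotonicity.

The functional $\langle\cdot\rangle$ is monotone, subadditive and positively homogeneous. It satisfies $\langle1\rangle=1$ and $\langle\sqrt G\rangle\le\sqrt{\langle G\rangle}$. Its value is unchanged if $N$ is shifted by a constant, or if $G$ is modified for finitely many $N$.

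In Sections 4 and 5 we write $\mu=\mu_N^f$ and $\nu_t=\nu_{N,t}^f$. Expressions inside $\langle\cdot\rangle$ are functions of $(f,N)$. A maximum over an empty set is $0$.

**Lemma 7 (insertion gains little).** In the setting of (4), let
$$Y_{s,t}=\log Z_{N+s}^f(W)-\log Z_N^f(W^-).$$
For every even $s$ and every $h>0$,
$$\Big\langle\max_{0\le t\le N}\mathbb P(Y_{s,t}\ge h)\Big\rangle\le\frac{\ell_s}h.$$

*Proof.* By (4) and (2), $\mathbb E(Y_{s,t})_-\le\ell_s$. If $\delta m\ge h$, then for all real $z,y$,
$$\min(z+y,2\delta m)-\min(z,2\delta m)\ \ge\ h\mathbf 1_{\{y\ge h\}}-h\mathbf 1_{\{z>\delta m\}}-y_-.$$
Put $c_N=\mathbb E\min(\log Z_N^f,2\delta m)$. Taking $z=\log Z_N^f(W^-)$ and $y=Y_{s,t}$ gives
$$h\max_t\mathbb P(Y_{s,t}\ge h)\le c_{N+s}-c_N+h\,\mathbb P(\log Z_N^f>\delta m)+\ell_s.$$
By (2), $-\mathbb E(\log Z_N)_-\le c_N\le2\delta m$. The differences $c_{N+s}-c_N$ telescope. So, for $(m,\delta)$-tame $f$, the average of the right side over $1\le N\le m$ is at most
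$$2s\delta+\frac1m\sum_{i=1}^s\mathbb E(\log Z_i)_-+h\delta+\ell_s.$$
Let $m\to\infty$ and then $\delta\to0$. ∎

### 4.2 Decay of the ordered atoms

For $b\ge0$, set
$$T_{M,b}(f,N)=\max_{0\le t\le N}\mathbb E\min\big(1,M^b\tau_M(\nu_t)\big),\qquad T_M=T_{M,0}.$$

**Proposition 8.** For every $b\ge0$, $\langle T_{M,b}\rangle\to0$ as $M\to\infty$.

*Proof.* We have $T_{M,b}\le M^{-1}+\max_t\mathbb P(\tau_M(\nu_t)\ge M^{-b-1})$. So it suffices to prove, for every $b>0$, that
$$\big\langle\max_t\mathbb P(\tau_M(\nu_t)\ge M^{-b})\big\rangle\to0. \tag{11}$$

Apply Lemma 6 with $\theta=1/(2b+4)$. For large $M$, let $r$ be the largest integer with $A=e^{cr}\le M^{b+2}$. Put $s=r\sigma$ and $q=\mathbb P(V_s\ge A)$. Then
$$s\asymp\log M,\qquad A\ge e^{-c}M^{b+2},\qquad q\ge M^{-1/2}.$$

Let $\nu$ be a deterministic, finitely supported probability with $\tau_M(\nu)\ge M^{-b}$. Its support has more than $M$ points. By continuity, there is $u\in(0,1]$ with $\sum_x(\nu(x)\wedge u)=Mu$. At most $M$ sites have mass greater than $u$, so $Mu\ge\tau_M(\nu)\ge M^{-b}$.

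The variable
$$\Sigma=\sum_x(\nu(x)\wedge u)\mathbf 1_{\{V_s(x)\ge A\}}$$
has mean $qMu$. By (3), its variance is at most $(2s+1)^dqMu^2$. For large $M$, uniformly in $\nu$, Chebyshev's inequality gives
$$\mathbb P(\Sigma\le qMu/2)\le\frac{4(2s+1)^d}{qM}\le\frac12.$$
Thus, with probability at least $1/2$,
$$\sum_x\nu(x)V_s(x)\ge A\Sigma\ge\tfrac12AqM^{-b}\ge M.$$

Apply this in (4), conditionally on $W^-$. For every $t$, we get
$$\mathbb P(\tau_M(\nu_t)\ge M^{-b})\le2\,\mathbb P(Y_{s,t}\ge\log M).$$
By Lemma 7, the left side of (11) is at most $2\ell_s/\log M$. This tends to $0$ by Lemma 5(a). ∎

### 4.3 Moderate weights

To avoid further moment assumptions, we will resample only weights in a compact interval. For $L>1$, let
$$S_v=\{y:L^{-1}\le W(v,y)\le L\}$$
be the set of *moderate* sites at time $v$. Call $L$ *admissible* if the law of $W$ conditioned on $[L^{-1},L]$ is defined and is not a point mass. All large $L$ are admissible.

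**Lemma 9.** For every $\varepsilon>0$, there are an admissible $L$ and $\rho>0$ such that
$$\Big\langle\max_{1\le v\le N}\mathbb P(\nu_v(S_v)<\rho)\Big\rangle\le\varepsilon.$$

*Proof.* We may work with length $N+2$. Given $1\le v\le N+2$, choose $0\le t\le N$ with $v\in\{t+1,t+2\}$, and delete these two layers. The set
$$H=\{x:x+e_1\in S_{t+1},\ x\in S_{t+2}\}$$
is independent of $W^-$. By Markov's inequality,
$$\mathbb P(\nu_t^-(H)<1/2)\le4\,\mathbb P(W\notin[L^{-1},L]).$$
Keep only the paths with $(\omega_t,\omega_{t+1},\omega_{t+2})=(x,x+e_1,x)$ for some $x\in H$. This gives
$$\nu^f_{N+2,v}(S_v)\ge e^{-Y_{2,t}}(2dL)^{-2}\nu_t^-(H).$$
With $\rho=e^{-h}/(8d^2L^2)$, it follows that
$$\mathbb P\big(\nu^f_{N+2,v}(S_v)<\rho\big)\le4\,\mathbb P(W\notin[L^{-1},L])+\mathbb P(Y_{2,t}\ge h).$$
Apply Lemma 7, and take $L$ and $h$ large. ∎

## 5. Decay of correlations

For $u\le v$, let $P_{u,v}(x,y)=\mu(\omega_v=y\mid\omega_u=x)$. Here $x$ ranges over the support of $\nu_u$, which is finite and deterministic. Define
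$$C_{u,v}(x,y)=\nu_u(x)\big(P_{u,v}(x,y)-\nu_v(y)\big),$$
$$D(u,v)=\|C_{u,v}\|,\qquad D^L(u,v)=\sum_x\sum_{y\in S_v}|C_{u,v}(x,y)|.$$

**Proposition 10.** Fix an admissible $L$, and let
$$\mathcal E_n(f,N)=\max_{0\le t\le N-n}\ \min_{t\le u<v\le t+n}\mathbb ED^L(u,v).$$
Then $\langle\mathcal E_n\rangle\to0$ as $n\to\infty$.

*Proof.* Fix integers $k,M_1,M_2\ge2$ and numbers $\zeta,\chi>0$. Until Step 5, also fix $f$, $N$ and a window $[t,t+n]\subset[0,N]$.

*Step 1: approximate conditional independence.* For $u<v$, put
$$\kappa(u,v)=\mathbb E\,\mu\big[\|P_{u,v}(\omega_u,\cdot)\|_2^2\big]\in[0,1].$$
Color the pair $\{u,v\}$ by $\lfloor\kappa(u,v)/\zeta\rfloor$. By Ramsey's theorem, there is $n_0(k,\zeta)$ such that, for $n\ge n_0(k,\zeta)$, the window contains deterministic times $t_0<\dots<t_k$ whose pairs all have the same color.

For $1\le j\le k$, the Markov property shows that $P_{t_0,t_j}(\omega_{t_0},\cdot)$ is the $\mu$-conditional expectation of $P_{t_{j-1},t_j}(\omega_{t_{j-1}},\cdot)$ given $\omega_{t_0}$. Their difference $\Delta_j$ therefore satisfies
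$$\mathbb E\,\mu\big[\|\Delta_j\|_2^2\big]=\kappa(t_{j-1},t_j)-\kappa(t_0,t_j)\le\zeta.$$
Both probability vectors have $\mu$-mean $\nu_{t_j}$. Use Cauchy–Schwarz on the $M_1$ largest atoms of $\nu_{t_j}$, and the triangle inequality elsewhere. This gives
$$\mathbb E\,\mu\big[\|\Delta_j\|\big]\le\sqrt{M_1\zeta}+2T_{M_1}.$$

Let $\pi$ be the law of $(\omega_{t_0},\dots,\omega_{t_k})$ under $\mu$, and set
$$\hat\pi(x,y_1,\dots,y_k)=\nu_{t_0}(x)\prod_{j=1}^kP_{t_0,t_j}(x,y_j).$$
We pass from $\pi$ to $\hat\pi$ by replacing the transition kernels one at a time, starting with the last. Replacing the $j$-th kernel changes the law by $\mu[\|\Delta_j\|]$ in norm. Hence
$$\mathbb E\|\pi-\hat\pi\|\le\xi:=k\big(\sqrt{M_1\zeta}+2T_{M_1}\big). \tag{12}$$

*Step 2: resampling $k$ layers.* We realize $W$ as follows. Start with an environment $W'$ of the original law. Independently resample every moderate weight in the layers $t_1,\dots,t_k$, using the law of $W$ conditioned on $[L^{-1},L]$. The resulting environment $W$ has the original law and the same moderate sets as $W'$. Primes will denote objects computed in $W'$.

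Put $R_j(y)=W(t_j,y)/W'(t_j,y)\in[L^{-2},L^2]$. Then $\pi$ is obtained from $\pi'$ by multiplying by $\prod_jR_j(y_j)$ and normalizing. Let $\tilde\pi$ be obtained from $\hat\pi'$ in the same way. Multiplying by a function with values in $[C^{-1},C]$ and normalizing is a $2C^2$-Lipschitz operation on probabilities, for the norm $\|\cdot\|$. So (12) gives
$$\mathbb E\|\pi-\tilde\pi\|\le2L^{4k}\xi. \tag{13}$$

Explicitly, $\tilde\pi(x,y_1,\dots,y_k)=w(x)\prod_jQ_j(x,y_j)$, where
$$g_j(x)=\log\sum_yP'_{t_0,t_j}(x,y)R_j(y),\qquad Q_j(x,y)=P'_{t_0,t_j}(x,y)R_j(y)e^{-g_j(x)},$$
and $w$ is the probability
$$w(x)\ \propto\ \nu'_{t_0}(x)\exp\Big(\sum_{j=1}^kg_j(x)\Big).$$
Given $W'$, the functions $g_1,\dots,g_k$ are independent. They satisfy $|g_j|\le a:=2\log L$.

*Step 3: some layer has little influence on $w$.* Let $\bar g_j=\mathbb E[g_j\mid W']$, and put
$$I_j=\mathbb E\sum_xw(x)\big(g_j(x)-\bar g_j(x)\big).$$

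We first bound $\sum_jI_j$ from above. Put $M=\lceil e^{\chi k}\rceil$ and $b=4(\log L)/\chi$. Let $B$ be the set of the $M$ largest atoms of $\nu'_{t_0}$, or its whole support if that is smaller. This set is determined by $W'$.

By Hoeffding's lemma, given $W'$, each $\Gamma(x)=\sum_j(g_j(x)-\bar g_j(x))$ is sub-Gaussian with variance proxy $ka^2$. Therefore
$$\mathbb E\max_{x\in B}\Gamma(x)_+\le a\sqrt{2k\log(M+1)}.$$
Also $|\Gamma|\le2ak$, and
$$w(B^c)\le L^{4k}\tau_M(\nu'_{t_0})\le M^b\tau_M(\nu'_{t_0}).$$
Consequently,
$$\frac1k\sum_{j=1}^kI_j\le\iota:=a\sqrt{\frac{2\log(M+1)}k}+2aT_{M,b}. \tag{14}$$

Next we bound each $I_j$ from below. Resample the moderate weights of layer $t_j$ once more, and denote the resulting objects by $W^*$, $g_j^*$ and $w^*$. Given $W'$, the function $g_j^*$ is independent of $w$ and has mean $\bar g_j$. The pairs $(w,g_j)$ and $(w^*,g_j^*)$ are exchangeable. Moreover, $\log(w/w^*)-(g_j-g_j^*)$ does not depend on $x$. These three facts give, in order, the equalities in
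$$\begin{aligned}
I_j&=\mathbb E\sum_xw\,(g_j-g_j^*)=\frac12\mathbb E\sum_x(w-w^*)(g_j-g_j^*)\\
&=\frac12\mathbb E\sum_x(w-w^*)\log\frac w{w^*}\ \ge\ \frac12\mathbb E\|w-w^*\|^2.
\end{aligned}$$
The last step is Pinsker's inequality, applied in both directions. By (14), there is a deterministic $j$ for which
$$\mathbb E\|w-w^*\|\le\sqrt{2\iota}. \tag{15}$$

*Step 4: small influence implies small correlation.* Fix this $j$, and put
$$\bar Q(y)=\sum_xw(x)Q_j(x,y),\qquad \tilde C(x,y)=w(x)\big(Q_j(x,y)-\bar Q(y)\big).$$
Let $R^*(y)=W^*(t_j,y)/W(t_j,y)$. Since $e^{g_j^*(x)-g_j(x)}=\sum_yQ_j(x,y)R^*(y)$,
$$w^*(x)-w(x)=\frac{\sum_y\tilde C(x,y)R^*(y)}{\sum_y\bar Q(y)R^*(y)}.$$
The denominator is at most $L^2$.

Because $L$ is admissible,
$$c_L:=\inf_{z\in\mathbb R}\mathbb E\big[\,|W-z|\ \big|\ L^{-1}\le W\le L\big]>0.$$
Given $(W',W)$, the variables $R^*(y)$ are independent. Integrating first over a single one of them, with $y\in S_{t_j}$, shows that for each $x$,
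$$\mathbb E\Big[\Big|\sum_y\tilde C(x,y)R^*(y)\Big|\ \Big|\ W',W\Big]\ge\frac{c_L}L\max_{y\in S_{t_j}}|\tilde C(x,y)|.$$
Summing over $x$ and using (15), we get
$$\mathbb E\sum_x\max_{y\in S_{t_j}}|\tilde C(x,y)|\le L^3c_L^{-1}\sqrt{2\iota}. \tag{16}$$

The array $\tilde C$ is the joint law of $(x,y_j)$ under $\tilde\pi$ minus the product of its marginals. The array $C_{t_0,t_j}$ is the same object for $\pi$. Hence $\|C_{t_0,t_j}-\tilde C\|\le3\|\pi-\tilde\pi\|$. Also $\sum_x|C_{t_0,t_j}(x,y)|\le2\nu_{t_j}(y)$.

Split the sum over $y$ in $D^L(t_0,t_j)$ into the $M_2$ largest atoms of $\nu_{t_j}$ and the rest. By (13) and (16),
$$\mathbb ED^L(t_0,t_j)\le M_2\big(L^3c_L^{-1}\sqrt{2\iota}+6L^{4k}\xi\big)+2T_{M_2}. \tag{17}$$

*Step 5: limits.* The right side of (17) does not depend on the window. It therefore bounds $\mathcal E_n(f,N)$ for all $(f,N)$ and all $n\ge n_0(k,\zeta)$.

Apply $\langle\cdot\rangle$ and let $n\to\infty$. Then let $\zeta\to0$, and then $M_1\to\infty$. By Proposition 8, the term containing $\xi$ vanishes, so
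$$\limsup_n\langle\mathcal E_n\rangle\le M_2L^3c_L^{-1}\sqrt{2\langle\iota\rangle}+2\langle T_{M_2}\rangle.$$
Now let $k\to\infty$, keeping $\chi$, and hence $b$, fixed. Proposition 8 gives $\limsup_k\langle\iota\rangle\le a\sqrt{2\chi}$. Finally let $\chi\to0$, and then $M_2\to\infty$. ∎

We now remove the restriction to moderate sites.

**Proposition 11.** Let $\mathcal D_n(f,N)=\max_{0\le t\le N-n}\mathbb ED(t,t+n)$. Then $\langle\mathcal D_n\rangle\to0$ as $n\to\infty$.

*Proof.* We have
$$D(t,v)=\sum_z\nu_t(z)\|P_{t,v}(z,\cdot)-\nu_v\|\le2.$$
By the Markov property, $D(t,v)$ is nonincreasing in $v$. So $\mathcal D_n$ is nonincreasing in $n$.

Let $t\le u<v$. Put $e(x)=\sum_{y\in S_v}|P_{u,v}(x,y)-\nu_v(y)|$. Then
$$\|P_{u,v}(x,\cdot)-\nu_v\mathbf 1_{S_v}\|=P_{u,v}(x,S_v^c)+e(x)\le1-\nu_v(S_v)+2e(x).$$
The signed measure $\varphi_z=P_{t,u}(z,\cdot)-\nu_u$ has total mass zero, so
$$P_{t,v}(z,\cdot)-\nu_v=\sum_x\varphi_z(x)\big(P_{u,v}(x,\cdot)-\nu_v\mathbf 1_{S_v}\big).$$
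Moreover, $\sum_z\nu_t(z)|\varphi_z(x)|\le2\nu_u(x)$. Taking norms and averaging over $z$ gives
$$D(t,v)\le\big(1-\nu_v(S_v)\big)D(t,u)+4D^L(u,v). \tag{18}$$

Fix $\varepsilon>0$, and take $L,\rho$ from Lemma 9. Divide a window $[t,t+Jn]\subset[0,N]$ into $J$ consecutive windows of length $n$. In the $i$-th one, choose deterministic $u_i<v_i$ with $\mathbb ED^L(u_i,v_i)\le\mathcal E_n$. By (18) and monotonicity,
$$\begin{aligned}
D(t,t+Jn)\sum_{i=1}^J\nu_{v_i}(S_{v_i})&\le\sum_{i=1}^J\big(D(t,u_i)-D(t,v_i)+4D^L(u_i,v_i)\big)\\
&\le2+4\sum_{i=1}^JD^L(u_i,v_i).
\end{aligned}$$
For any random variable $X\in[0,2]$, we have $\mathbb E[X\nu_v(S_v)]\ge\rho\big(\mathbb EX-2\mathbb P(\nu_v(S_v)<\rho)\big)$. It follows that
$$\mathcal D_{Jn}\le2\max_{1\le v\le N}\mathbb P(\nu_v(S_v)<\rho)+\frac2{\rho J}+\frac4\rho\mathcal E_n.$$
By Lemma 9 and Proposition 10, $\lim_n\langle\mathcal D_n\rangle\le2\varepsilon+2/(\rho J)$. Let $J\to\infty$, and then $\varepsilon\to0$. ∎

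**Corollary 12.** We have
$$\lim_{n\to\infty}\Big\langle\max_{n\le t\le N}\mathbb E\psi_{2n}(\nu_t)\Big\rangle=0.$$
In particular, $\varepsilon_K:=\langle\mathbb E\psi_K(\nu^f_{N,N})\rangle\to0$ as $K\to\infty$.

*Proof.* Let $n\le t\le N$, and write $D=D(t-n,t)$. Under $\mu$, we always have $|\omega_t-\omega_{t-n}|\le n$. Hence
$$(\nu_{t-n}\otimes\nu_t)\{(x,y):|x-y|>n\}\le D.$$
So some ball $B$ of radius $n$ satisfies $\nu_t(B^c)\le D$.

If the mode of $\nu_t$ lies in $B$, then $\psi_{2n}(\nu_t)\le D$. Otherwise every atom of $\nu_t$ has mass at most $D$, so $1\le\tau_M(\nu_t)+MD$. In both cases, for every $M\ge1$,
$$\psi_{2n}(\nu_t)\le\tau_M(\nu_t)+MD.$$
The first bracket in the statement is thus at most $\langle T_M\rangle+M\langle\mathcal D_n\rangle$. Let $n\to\infty$, and then $M\to\infty$. The second assertion follows by taking $t=N$, since $\psi_K$ is nonincreasing in $K$. ∎

## 6. Proofs of Theorems 1, 2 and 4

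**Proof of Theorem 2.** For every $\delta>0$, the point mass at $0$ is $(m,\delta)$-tame for all large $m$. For this initial law, $\psi_{2n}(\nu_{N,t})=0$ when $t<n$. The two assertions follow from Corollary 12 and Proposition 11. ∎

The next lemma converts bounds on $\langle\cdot\rangle$ into almost sure statements.

**Lemma 13.** Let $F$ be a measurable function from finitely supported probabilities to $[0,1]$, and let $G(f,N)=\mathbb EF(\nu^f_{N,N})$. Then, almost surely,
$$\limsup_{n\to\infty}\frac1n\sum_{i=1}^nF(f_i)\le\langle G\rangle.$$

*Proof.* Let $\mathcal F_i$ be generated by the first $i$ layers, and put $X_{i,N}=\log(Z_{i+N}/Z_i)$. Given $\mathcal F_i$, the pair $(f_{i+N},X_{i,N})$ has the law of $(\nu^f_{N,N},\log Z_N^f)$ with $f=f_i$.

We use a standard fact. If $N$ is fixed and the variables $\xi_i$ are uniformly bounded and $\mathcal F_{i+N}$-measurable, then
$$\frac1n\sum_{i=1}^n\big(\xi_i-\mathbb E[\xi_i\mid\mathcal F_i]\big)\to0\quad\text{a.s.} \tag{19}$$
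This is the martingale strong law, applied on each residue class modulo $N$.

We first show that most $f_i$ are tame. By (2), for $u\ge0$,
$$\mathbb P\big((X_{i,N})_->u+\log2\ \big|\ \mathcal F_i\big)\le2\,\mathbb P(\log Z_N<-u).$$
So, given $\mathcal F_i$, the variable $(X_{i,N})_-$ is stochastically dominated by a fixed law whose mean is at most $\gamma_N:=\log2+2\mathbb E|\log Z_N|$. On each residue class modulo $N$, the quantile coupling bounds these variables by an i.i.d. sequence with that law. Hence
$$\limsup_n\frac1n\sum_{i=1}^n(X_{i,N})_-\le\gamma_N\quad\text{a.s.}$$
On the other hand, $\sum_{i=1}^nX_{i,N}=\sum_{j=1}^N(\log Z_{n+j}-\log Z_j)$. By Lemma 5(b), $\limsup_n n^{-1}\sum_{i=1}^nX_{i,N}\le0$ almost surely. Therefore
$$\limsup_n\frac1n\sum_{i=1}^n(X_{i,N})_+\le\gamma_N\quad\text{a.s.}$$

Put $r_m=m^{-1}\max_{N\le m}\gamma_N$, which tends to $0$ by Lemma 5(a). Applying (19) to $\mathbf 1_{\{X_{i,N}>\delta m\}}$ gives
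$$\limsup_n\frac1n\sum_{i=1}^n\frac1m\sum_{N=1}^m\mathbb P(X_{i,N}>\delta m\mid\mathcal F_i)\le\frac{r_m}\delta\quad\text{a.s.}$$
So, almost surely, the set of $i$ for which $f_i$ is not $(m,\delta)$-tame has upper density at most $r_m/\delta^2$.

Finally, apply (19) to $F(f_{i+N})$ for $N=1,\dots,m$. Almost surely,
$$\begin{aligned}
\limsup_n\frac1n\sum_{i=1}^nF(f_i)&=\limsup_n\frac1n\sum_{i=1}^n\frac1m\sum_{N=1}^mG(f_i,N)\\
&\le\frac{r_m}{\delta^2}+\sup_{f\ (m,\delta)\text{-tame}}\frac1m\sum_{N=1}^mG(f,N).
\end{aligned}$$
Let $m\to\infty$, and then let $\delta\to0$ along a sequence. ∎

**Proof of Theorem 1.** For (a), apply Lemma 13 with $F=\psi_K$, and use Corollary 12. By Markov's inequality, the set $\{N:\psi_K(f_N)\ge\delta\}$ then has upper density at most $\varepsilon_K/\delta$. Choosing $K$ with $\varepsilon_K\le\delta^2$ gives (1) with diameter $2K$ and $\theta=1-\delta$.

For (b), apply Lemma 13 with $F=\min(1,M^b\tau_M)$, and use Proposition 8. ∎

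**Proof of Theorem 4.** Write $q_N(h)=\sup_z\mathbb P(z\le\log Z_N\le z+h)$. Let $f^{(m)}$ put mass $1/2$ at each of $0$ and $5me_1$. For $N\le m$,
$$Z_N^{f^{(m)}}=\tfrac12(Z_N+Z_N'),$$
where $Z_N'$ is an independent copy of $Z_N$. By Lemma 5(a), for each $\delta>0$ the law $f^{(m)}$ is $(m,\delta)$-tame for all large $m$.

For $N\le m$, the endpoint law is carried by two balls at distance at least $3m$, with masses proportional to $Z_N$ and $Z_N'$. If $3m>K$ and $|\log Z_N-\log Z_N'|\le1$, then $\psi_K$ of this law is at least $1/(1+e)$. Also
$$q_N(1)^2\le\mathbb P(|\log Z_N-\log Z_N'|\le1).$$
Hence, for every $K$,
$$\limsup_{m\to\infty}\frac1m\sum_{N=1}^mq_N(1)^2\le(1+e)\,\varepsilon_K.$$
By Corollary 12, the left side is zero. So $q_N(1)\to0$ along a set $\mathcal N$ of density one. Since $q_N(h)\le\lceil h\rceil q_N(1)$, the same set works for every $h$. The statement about the variance follows from Chebyshev's inequality. ∎
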